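\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}

\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{rmks}[equation]{Remarks}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\mc}[1]{\mathcal{#1}}

\title{$\A^1$-connected threefolds are unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth projective $\A^1$-connected (equivalently, universally $R$-trivial) threefold over an algebraically closed field of characteristic zero is unirational. The same holds over every large field of characteristic zero, such as $\mathbb R$ or $\mathbb Q_p$. In particular, smooth $\A^1$-contractible complex threefolds and smooth specializations of retract rational threefolds are unirational. In higher dimensions we obtain partial results.
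\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$ of characteristic zero, and let $L/k$ be a field extension. Two $L$-points of $X$ are $R$-equivalent if they can be joined by a chain of morphisms $\P^1_L\to X_L$. One calls $X$ \emph{universally $R$-trivial} if $X(L)$ consists of exactly one $R$-equivalence class for every $L/k$. By a theorem of A.~Asok and F.~Morel~\cite[Theorem 2.4.3]{AM11}, this happens if and only if $X$ is connected in the sense of $\A^1$-homotopy theory.

A retract rational variety is both unirational and $\A^1$-connected (see~\cite[Theorem 2.3.6]{AM11}), and each of these two properties implies rational connectedness. Unirational varieties need not be $\A^1$-connected, as the threefold of M.~Artin and D.~Mumford shows. In the other direction, it is an open problem whether every $\A^1$-connected smooth projective variety is retract rational; see~\cite[Remarque 3.8]{CT18}. A positive answer would require in particular that \emph{every such variety be unirational}. This weaker problem is the subject of the present paper. Its difficulty is that the hypothesis provides only chains of rational curves, whereas the conclusion asks for a single rational variety dominating $X$.

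Over an algebraically closed field, $\A^1$-connected curves and surfaces are rational~\cite[Corollary 2.4.7]{AM11}. Retract rationality has recently been deduced from universal $R$-triviality for semisimple simply connected groups~\cite{Ret26}. It is also known that $\A^1$-connectedness is strictly stronger than the existence of a decomposition of the diagonal, even among rationally connected varieties; see the work of Asok~\cite{Aso16} and of E.~Fiammengo and M.~L\"uders~\cite{FL26}. We know of no earlier result deriving unirationality from $\A^1$-connectedness for arbitrary varieties of a given dimension $\geqslant 3$.

Our main theorem solves the problem in dimension three. Recall that a field $k$ is \emph{large} if every smooth $k$-variety with a $k$-point has a Zariski dense set of $k$-points. Algebraically closed, real closed and $p$-adic fields are large.

\begin{thm}\label{thm.main}
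Let $k$ be a large field of characteristic zero, and let $X$ be a smooth projective $\A^1$-connected $k$-variety of dimension $n$.
\begin{enumerate}[label=(\alph*)]
\item If $n\leqslant 3$, then $X$ is $k$-unirational.
\item If $n\geqslant 3$, then a general $k$-point of $X$ lies on a $k$-unirational subvariety of dimension at least $3$.
\end{enumerate}
\end{thm}

For rationally connected varieties the analogous statement is not expected to hold: general conic bundles over $\P^2_{\C}$ with discriminant of large degree are conjectured not to be unirational; see~\cite{DJR26}. (The preprint~\cite{Mag26} asserts, on the contrary, that rational connectedness implies unirationality. We have not verified it and do not use it; like the later paper~\cite{DJR26}, we regard that question as open.) Theorem~\ref{thm.main} implies that every smooth $\A^1$-contractible complex threefold is unirational, and that so is every smooth specialization of a retract rational threefold; see Section~\ref{sect.applications}.

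We deduce Theorem~\ref{thm.main} from Theorems~\ref{thm.fibration} and~\ref{thm.confine}, which hold in every dimension and over every field of characteristic zero. Write $F=k(X)$, and let $\eta\in X(F)$ be the $F$-point given by the generic point of $X$.

\begin{thm}\label{thm.fibration}
Let $X$ be a projective variety over a field $k$ of characteristic zero.
\begin{enumerate}[label=(\alph*)]
\item There is an $F$-unirational subvariety $O\subset X_F$ passing through $\eta$ which contains every $F$-unirational subvariety passing through $\eta$.
\item After replacing $X$ by a suitable smooth projective birational model, there are a smooth projective $k$-variety $B$ and a surjective morphism $\pi\colon X\to B$ with geometrically integral generic fiber, such that $O$ is the fiber of $\pi_F$ over $\pi(\eta)\in B(F)$.
\end{enumerate}
\end{thm}

The second result says that, under a condition on the generic fiber, a chain of rational curves starting at $\eta$ can never leave $O$.

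\begin{thm}\label{thm.confine}
Let $\pi\colon X\to B$ be as in Theorem~\ref{thm.fibration}(b), let $K=k(B)$, and let $W$ be the generic fiber of $\pi$. Assume that
\begin{itemize}
\item[$(*)$] for every finitely generated field extension $L/K$, the set $W(L)$ is either empty or Zariski dense in $W_L$.
\end{itemize}
Then every point of $X(F)$ which is $R$-equivalent to $\eta$ lies on $O$. Condition $(*)$ is satisfied if $\dim(W)\leqslant 1$.
\end{thm}

We add some comments on the scope of these results.

\begin{rmks}\label{rmks.scope}
\begin{enumerate}
\item We do not prove that $\A^1$-connected threefolds are retract rational, nor that $\A^1$-connected varieties of dimension $\geqslant 4$ are unirational. Both questions remain open.

\item It is an open question whether the rational points of a smooth projective rationally connected variety in characteristic zero are dense as soon as there is one. A positive answer would give $(*)$, and hence Theorem~\ref{thm.main}(a) in all dimensions; see Proposition~\ref{prop.general}. For fourfolds we list the remaining cases in the Appendix.

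\item If the chains joining $\eta$ to the $k$-points of $X$ can be taken to have length one, then $X$ is unirational in every dimension; see Corollary~\ref{cor.direct}.

\item Theorem~\ref{thm.main} fails for singular varieties, and it fails if $R$-equivalence is replaced by rational equivalence of zero-cycles; see Section~\ref{sect.counterexamples}.
\end{enumerate}
\end{rmks}

The argument runs as follows. Subvarieties of $X_F$ through $\eta$ are correspondences from $X$ to itself which contain the diagonal. Composing them yields Theorem~\ref{thm.fibration} (Section~\ref{sect.fibration}). The parametrization of $O$ depends on the point $\eta$, and it specializes to a parametrization of the fiber through any point of a dense open subset of $X$ (Section~\ref{sect.specialization}). A rational curve leaving $O$ would therefore produce a unirational variety strictly larger than $O$. This proves Theorem~\ref{thm.confine} (Section~\ref{sect.confine}), and shows that $\dim(W)\geqslant 2$ for an $\A^1$-connected threefold. One more dimension is supplied by a rational curve defined over $k$ (Section~\ref{sect.main}).

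The construction of $\pi$ is modeled on the rationally connected quotient of F.~Campana and of J.~Koll\'ar, Y.~Miyaoka and S.~Mori; see~\cite[IV.4, IV.5]{Kol96}. Proving unirationality by pulling back a fibration along a rational multisection is a classical idea of F.~Enriques. Our last step is the one used by Koll\'ar in~\cite[Corollary 1.8]{Kol99}. For related unirationality criteria for conic bundles, see the work of M.~Mella~\cite{Mel14}; for the role of the generic point in $\A^1$-connectedness, see~\cite{CT18} and~\cite{BHS23}.

\section{Notation and preliminaries}\label{sect.prelim}

\subsection*{Varieties and unirationality}
All fields have characteristic zero. A variety over a field $L$ is a geometrically integral separated $L$-scheme of finite type, and subvarieties are closed. An integral $L$-scheme $V$ of finite type is \emph{$L$-unirational} if there is a dominant rational map $\A^N_L\dashrightarrow V$ for some $N\geqslant 0$. Equivalently, $L(V)$ embeds over $L$ in $L(t_1,\dots,t_N)$. Such a $V$ is geometrically integral, and $V_{L'}$ is $L'$-unirational for every field extension $L'/L$.

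\begin{lemma}\label{lem.tower}
Let $T\to V$ be a flat morphism of $L$-schemes of finite type. Suppose that $V$ is $L$-unirational and that the generic fiber of $T\to V$ is integral and $L(V)$-unirational. Then $T$ is integral and $L$-unirational.
\end{lemma}

\begin{proof}
By flatness, every associated point of $T$ lies in the generic fiber. Hence $T$ is integral. We have $L(T)\subset L(V)(t_1,\dots,t_N)$ and $L(V)\subset L(s_1,\dots,s_M)$ for some $M$ and $N$, so $L(T)\subset L(s_1,\dots,s_M,t_1,\dots,t_N)$.
\end{proof}

\subsection*{$R$-equivalence}

\begin{defin}
Let $X$ be a projective $k$-variety and $L/k$ be a field extension. \emph{$R$-equivalence} is the equivalence relation on $X(L)$ generated by $c(0)\sim c(\infty)$, where $c$ ranges over the $L$-morphisms $\P^1_L\to X_L$. We write $X(L)/R$ for the set of classes.
\end{defin}

For smooth projective $X$, the set $X(L)/R$ is a birational invariant~\cite[Proposition 10]{CTS77}. Hence so is universal $R$-triviality. A smooth projective universally $R$-trivial variety has a $k$-point by definition. It is geometrically rationally chain connected, and therefore geometrically rationally connected~\cite[Theorem IV.3.10]{Kol96}.

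We will need the following theorem of Koll\'ar. For algebraically closed fields see~\cite[Theorem IV.3.9]{Kol96}, for local fields see~\cite[Theorem 1.4]{Kol99}, and for large fields see~\cite[Theorem 23]{Kol04}.

\begin{thm}\label{thm.kollar}
Let $X$ be a smooth projective geometrically rationally connected variety of positive dimension over a large field $k$. For every $x\in X(k)$ there is a $k$-morphism $c\colon\P^1_k\to X$ such that $c(0)=x$ and $c^*T_X$ is ample. \qed
\end{thm}

\section{Proof of Theorem~\ref{thm.fibration}}\label{sect.fibration}

We identify $X_F$ with the generic fiber of the first projection $X\times X\to X$. Then $\eta$ is the generic point of the diagonal. Let $\mc U$ be the set of $F$-unirational subvarieties of $X_F$ containing $\eta$. It is non-empty, since $\{\eta\}\in\mc U$.

Let $V,V'\in\mc U$, and let $\Gamma\subset X\times X$ be the closure of $V'$, with its reduced structure. Then $\Gamma$ is integral, it contains the diagonal, and its fiber over $\eta$ under the first projection is $V'$. Choose a dense open subset $X_1\subset X$ such that
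\[ \Gamma_1:=\Gamma\cap(X_1\times X)\longrightarrow X_1 \]
is flat. Set $V_1:=V\cap (X_1)_F$, and let $g\colon V_1\to X_1$ be the projection. The open subset $V_1$ of $V$ contains $\eta$, so $g$ sends the generic point of $V_1$ to the generic point of $X$. Define
\begin{equation}\label{e.T}
T:=V_1\times_{X_1}\Gamma_1\ \subset\ V_1\times_k X=V_1\times_F X_F,
\end{equation}
and let $q\colon T\to X_F$ be the second projection. It is a morphism of $F$-schemes.

\begin{claim}\label{claim.compose}
The scheme $T$ is integral, of dimension $\dim(V)+\dim(V')$. The closure $V''$ of $q(T)$ belongs to $\mc U$ and contains both $V$ and $V'$.
\end{claim}

The morphism $T\to V_1$ is flat. Its generic fiber is obtained from $V'$ by extending scalars along $g^*\colon F\to F(V)$. (In general this is not the embedding which makes $V$ an $F$-variety.) The generic fiber is therefore integral and $F(V)$-unirational, of dimension $\dim(V')$. By Lemma~\ref{lem.tower}, $T$ is integral and $F$-unirational, and it has the stated dimension. It follows that $V''$ is $F$-unirational.

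The fiber of $T\to V_1$ over the $F$-point $\eta$ is $\{\eta\}\times V'$, so $V'\subset V''$. Since $\Gamma$ contains the diagonal, $T$ contains the graph of the inclusion $V_1\hookrightarrow X_F$, so $V\subset V''$. This proves Claim~\ref{claim.compose}.

Now let $O$ be an element of $\mc U$ of maximal dimension. Given $V'\in\mc U$, apply Claim~\ref{claim.compose} with $V=O$. By maximality $V''=O$, and hence $V'\subset O$. This proves part (a).

For part (b), take $V=V'=O$ in the above construction, and write $O_1$ for $V_1$. The flat family $\Gamma_1\to X_1$ of closed subschemes of $X$ defines a $k$-morphism
\[ h\colon X_1\longrightarrow \Hilb(X/k). \]
Let $\Phi\subset (X_1)_F$ be the fiber of $h_F$ over the $F$-point $h(\eta)=[O]$.

\begin{claim}\label{claim.fiber}
The subschemes $\Phi$ and $O_1$ of $(X_1)_F$ have the same support.
\end{claim}

Since $V''=O$ and $T$ is reduced, $T$ is a closed subscheme of $O_1\times_F O$. Both schemes are integral of dimension $2\dim(O)$, so
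\[ T=O_1\times_F O. \]
By~\eqref{e.T}, the family $T\to O_1$ is classified by the restriction of $h_F$ to $O_1$. We have just seen that it is the constant family with fiber $O$. Thus $O_1\subset\Phi$.

Conversely, let $L/F$ be a field extension and $x\in\Phi(L)$. Then the fiber $\Gamma_x$ of $\Gamma_1$ over $x$ equals $O_L$. Since $\Gamma$ contains the diagonal, $x$ lies on $\Gamma_x$. Hence $x\in O_1(L)$. This proves Claim~\ref{claim.fiber}.

\smallskip
Let $B_1$ be the closure of $h(X_1)$ with its reduced structure, let $K\subset F$ be its function field, and let $W_1$ be the generic fiber of $X_1\to B_1$. Then $W_1$ is an integral $K$-scheme with function field $F$, and $\Phi=W_1\times_K F$. As the characteristic is zero, $\Phi$ is reduced. By Claim~\ref{claim.fiber}, $\Phi=O_1$. In particular $W_1$ is geometrically integral.

By resolution of singularities there are a smooth projective model $B$ of $K/k$, a smooth projective variety $X'$ with a birational morphism $X'\to X$, and a morphism $\pi\colon X'\to B$ inducing the inclusion $K\subset F$. The generic fiber $W$ of $\pi$ is a smooth projective $K$-variety birational to $W_1$. The morphism $X'_F\to X_F$ is an isomorphism over a neighborhood of $\eta$. Strict transform therefore gives a bijection between the subvarieties of $X_F$ and of $X'_F$ through $\eta$, which preserves inclusions and unirationality. Under this bijection $O$ corresponds to $W\times_KF$, which is the fiber of $\pi_F$ over $\pi(\eta)$. This proves part (b). \qed

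\section{Specialization of the parametrization}\label{sect.specialization}

In this section and the next, $\pi\colon X\to B$ is as in Theorem~\ref{thm.fibration}(b), $K=k(B)$, and $W$ is the generic fiber of $\pi$. Fix a dense open subset $B^\circ\subset B$ over which $\pi$ is smooth with geometrically integral fibers, and put $X^\circ:=\pi^{-1}(B^\circ)$. For $b\in B(L)$ we denote by $X_b$ the fiber of $\pi_L$ over $b$.

\begin{prop}\label{prop.open}
There is a dense open subset $U\subset X^\circ$ with the following property: for every field extension $L/k$ and every $x\in U(L)$, the fiber $X_{\pi(x)}$ is $L$-unirational.
\end{prop}

\begin{proof}
The first projection $X^\circ\times_BX^\circ\to X^\circ$ is smooth with geometrically integral fibers. Hence its source is integral. Its generic fiber is $O$. A dominant rational map $\A^N_F\dashrightarrow O$ thus spreads out to a dominant $X^\circ$-morphism
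\[ \varphi\colon\Omega\longrightarrow X^\circ\times_BX^\circ, \]
where $\Omega$ is a dense open subset of $X^\circ\times\A^N$. After shrinking $\Omega$, we may assume that $\varphi$ is flat. Let $U$ be the image of $\Omega$ in $X^\circ$; it is open and dense.

For $x\in U(L)$, the fiber $\Omega_x$ is a non-empty open subset of $\A^N_L$. The morphism $\varphi_x\colon\Omega_x\to X_{\pi(x)}$ is flat, and its target is integral. It is therefore dominant.
\end{proof}

Let $L/k$ be a field extension and $c\colon\P^1_L\to X_L$ be an $L$-morphism whose image meets $X^\circ_L$. Set $b:=\pi\circ c$ and $C:=b^{-1}(B^\circ_L)$. We write $Y_c\subset X_L$ for the closure of the image of $C\times_{B}X$. Thus $Y_c$ is swept out by the fibers of $\pi$ over the points of $b(C)$, and $\pi(Y_c)=b(\P^1_L)$. We denote by $s\in\P^1(L(s))$ the generic point of $\P^1_L$.

\begin{cor}\label{cor.sweep}
If the fiber $X_{b(s)}$ has an $L(s)$-point lying in $U$, then $Y_c$ is $L$-unirational.
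\end{cor}

\begin{proof}
The morphism $C\times_BX\to C$ is smooth, and its generic fiber $X_{b(s)}$ is $L(s)$-unirational by Proposition~\ref{prop.open}. By Lemma~\ref{lem.tower}, $C\times_BX$ is $L$-unirational, and it dominates $Y_c$.
\end{proof}

\section{Proof of Theorem~\ref{thm.confine}}\label{sect.confine}

Assume that $(*)$ holds. By induction on the length of a chain, it is enough to prove the following.

\begin{claim}\label{claim.link}
Let $c\colon\P^1_F\to X_F$ be an $F$-morphism such that $c(0)\in O$. Then the image of $c$ is contained in $O$.
\end{claim}

Put $b=\pi\circ c$. By Theorem~\ref{thm.fibration}(b), $b(0)=\pi(\eta)$. Hence the composite $\P^1_F\to B_F\to B$ sends $0$ to the generic point of $B$. It must then send the generic point of $\P^1_F$ to the generic point of $B$ as well. In this way $F(s)$ becomes a finitely generated extension of $K$, and
\[ X_{b(s)}=W\times_KF(s). \]
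This variety has the $F(s)$-point $c(s)$. By $(*)$, its $F(s)$-points are dense. The open subset $U\cap W$ of $W$ is non-empty, because it contains the generic point of $X$. Therefore $X_{b(s)}$ has an $F(s)$-point lying in $U$.

By Corollary~\ref{cor.sweep}, applied with $L=F$, the subvariety $Y_c\subset X_F$ is $F$-unirational. Since $b(0)\in B^\circ(F)$, it contains the fiber $X_{b(0)}=O$, and so it passes through $\eta$. Theorem~\ref{thm.fibration}(a) now gives $Y_c=O$. Consequently
\[ b(\P^1_F)=\pi(Y_c)=\{\pi(\eta)\}, \]
that is, $c$ maps into $O$. This proves Claim~\ref{claim.link}.

It remains to check $(*)$ when $\dim(W)\leqslant1$. If $\dim(W)=0$, then $W=\Spec K$. If $\dim(W)=1$, then $W$ is a smooth projective curve which becomes unirational over $F$. It thus has genus zero, and $W_L\simeq\P^1_L$ whenever $W(L)\neq\emptyset$. \qed

\begin{rmk}
Condition $(*)$ is needed only because the curve $c$ may lie entirely in the complement of $U$. This cannot happen for the first link of a chain starting at $\eta$, but we have no control over the later links. Over a large field one could deform the whole chain to an irreducible curve. That method is not available here, since the chain is defined over the function field $F$.
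\end{rmk}

\section{Proof of Theorem~\ref{thm.main}}\label{sect.main}

We first record what rational connectedness alone gives over a large field.

\begin{prop}\label{prop.onemore}
Let $k$ be a large field, and let $\pi\colon X\to B$, $W$ and $U$ be as in Section~\ref{sect.specialization}. Assume that $X$ is geometrically rationally connected and that $X(k)\neq\emptyset$.
\begin{enumerate}[label=(\alph*)]
\item If $\dim(B)\geqslant1$, then every $x\in U(k)$ lies on a $k$-unirational subvariety of $X$ of dimension $\dim(W)+1$.
\item If $\dim(B)\leqslant 1$, then $X$ is $k$-unirational.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By Theorem~\ref{thm.kollar} there is a morphism $c\colon\P^1_k\to X$ with $c(0)=x$ and $c^*T_X$ ample. If $b=\pi\circ c$ were constant, then $c$ would map into the fiber over $\pi(x)\in B^\circ(k)$, along which $\pi$ is smooth. The differential of $\pi$ would then give a surjection from $c^*T_X$ onto a trivial bundle of rank $\dim(B)$, contradicting ampleness. So $b$ is non-constant, and $\dim(Y_c)=\dim(W)+1$.

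Since $U$ is open and contains $c(0)$, it contains $c(s)$. By Corollary~\ref{cor.sweep}, $Y_c$ is $k$-unirational. It contains $X_{\pi(x)}$, and hence $x$.

(b) Since $k$ is large, $U(k)\neq\emptyset$. If $\dim(B)=0$, then $B=\Spec k$ and we conclude by Proposition~\ref{prop.open}. If $\dim(B)=1$, then the subvariety produced in (a) is all of $X$.
\end{proof}

\begin{prop}\label{prop.general}
Let $X$ be a smooth projective $\A^1$-connected variety of dimension $n$ over a large field $k$, and let $W$ be the generic fiber of the fibration in Theorem~\ref{thm.fibration}(b). If $X$ is not $k$-unirational, then $W$ does not satisfy $(*)$, and
\[ 2\leqslant\dim(W)\leqslant n-2. \]
\end{prop}

\begin{proof}
Universal $R$-triviality is a birational invariant of smooth projective varieties, so we may assume that $\pi\colon X\to B$ is a morphism. The variety $X$ is geometrically rationally connected and has a $k$-point $x_0$. By Proposition~\ref{prop.onemore}(b), $\dim(B)\geqslant2$, that is, $\dim(W)\leqslant n-2$.

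The points $\eta$ and $x_0$ are $R$-equivalent in $X(F)$. If $(*)$ held, Theorem~\ref{thm.confine} would give $\pi(x_0)=\pi(\eta)$ in $B(F)$. This is impossible: $\pi(x_0)$ lies over a closed point of $B$, while $\pi(\eta)$ lies over the generic point, and $\dim(B)>0$. Hence $(*)$ fails. By the last assertion of Theorem~\ref{thm.confine}, $\dim(W)\geqslant2$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm.main}]
If $n\leqslant3$, the inequalities of Proposition~\ref{prop.general} cannot both hold. This proves (a).

Part (b) is clear if $X$ is $k$-unirational. Otherwise $2\leqslant\dim(W)\leqslant n-2$. By Proposition~\ref{prop.onemore}(a), on the birational model carrying $\pi$, every $k$-point of $U$ lies on a $k$-unirational subvariety of dimension at least $3$. After shrinking $U$ we may identify it with an open subset of the original variety, and (b) follows.
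\end{proof}

\section{Counterexamples}\label{sect.counterexamples}

\begin{example}
Smoothness cannot be dropped from Theorem~\ref{thm.main}. Let $X\subset\P^4_\C$ be the cone over a smooth quartic surface $S\subset\P^3_\C$. Every $L$-point of $X$ lies on a line through the vertex defined over $L$, so $X(L)/R$ is a single point for every $L/\C$. However, $X$ is birational to $S\times\P^1$, which is not unirational. In this case $\pi$ is the projection from the blow-up of the vertex to $S$, and this blow-up is no longer universally $R$-trivial.
\end{example}

\begin{example}
Universal $R$-triviality cannot be replaced by universal triviality of the Chow group of zero-cycles. There are smooth projective complex surfaces $S$ of general type with universally trivial $CH_0$; see~\cite{Aso16}. The threefold $S\times\P^1$ has the same property and is not unirational.
\end{example}

\begin{example}
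The converse of Theorem~\ref{thm.main}(a) is false. The Artin--Mumford threefold~\cite{ArM72} is unirational and has non-trivial Brauer group, so it is not universally $R$-trivial; see~\cite[\S2.3]{AM11}. Here $O=X_F$. Thus the $R$-equivalence class of $\eta$ can be strictly smaller than $O(F)$.
\end{example}

\section{Applications}\label{sect.applications}

We begin with varieties which need not be proper.

\begin{cor}
Every smooth $\A^1$-connected complex threefold is unirational. In particular, so is every smooth $\A^1$-contractible complex threefold.
\end{cor}

\begin{proof}
A smooth proper compactification of an $\A^1$-connected variety is $\A^1$-connected~\cite[Proposition 4.2.7]{AO19}, and so is any smooth projective variety birational to it~\cite[Corollary 2.4.6]{AM11}. Now apply Theorem~\ref{thm.main}(a).
\end{proof}

Stable rationality and rationality specialize in smooth projective families in characteristic zero, by the theorems of J.~Nicaise and E.~Shinder~\cite{NS19} and of M.~Kontsevich and Yu.~Tschinkel~\cite{KT19}. We do not know whether the same is true of retract rationality or of unirationality. For threefolds, the first property specializes at least to the second.

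\begin{cor}
Let $k$ be an algebraically closed field, and let $\mc X$ be a smooth projective $k[[t]]$-scheme of relative dimension $3$ with geometrically connected fibers. If the geometric generic fiber of $\mc X$ is retract rational, then the special fiber $\mc X_0$ is unirational.
\end{cor}

\begin{proof}
After adjoining a root of $t$, which does not change $\mc X_0$, we may assume that the generic fiber is retract rational over $k((t))$. It is then universally $R$-trivial. The special fiber is rationally connected by~\cite[Theorem IV.3.11]{Kol96}.

For a smooth projective scheme over a henselian discrete valuation ring of residue characteristic zero, with geometrically rationally connected special fiber, specialization is a bijection on $R$-equivalence classes~\cite[Theorem 2]{Kol04}. Applying this over $L[[t]]$, we obtain a bijection
\[ \mc X(L((t)))/R\longrightarrow\mc X_0(L)/R \]
for every $L/k$. Hence $\mc X_0$ is universally $R$-trivial, and Theorem~\ref{thm.main}(a) applies.
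\end{proof}

Our proof also determines the $R$-equivalence class of the generic point on any rationally connected threefold which fails to be unirational.

\begin{cor}
Let $X$ be a smooth projective rationally connected threefold over an algebraically closed field $k$. If $X$ is not unirational, then on a suitable smooth projective birational model one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The $R$-equivalence class of $\eta$ in $X(F)$ is $\{\eta\}$.
\item There is a morphism from $X$ to a surface whose generic fiber is a conic, and the $R$-equivalence class of $\eta$ consists of the $F$-points of the fiber through $\eta$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition~\ref{prop.onemore}(b), $\dim(W)\leqslant1$. By Theorem~\ref{thm.confine}, the class of $\eta$ is contained in $O(F)$. Since $O$ is either $\{\eta\}$ or isomorphic to $\P^1_F$, the class is all of $O(F)$.
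\end{proof}

Finally, Theorem~\ref{thm.fibration} yields a criterion valid in every dimension and over every field of characteristic zero.

\begin{cor}\label{cor.direct}
Let $X$ be a projective $k$-variety. Suppose that for every $x$ in a Zariski dense subset of $X(k)$ there is a morphism $c\colon\P^1_F\to X_F$ with $c(0)=\eta$ and $c(\infty)=x$. Then $X$ is $k$-unirational.
\end{cor}

\begin{proof}
By Theorem~\ref{thm.fibration}(a), $O$ contains the images of all these curves. It therefore contains a dense subset of $X_F$, so $O=X_F$ and $B=\Spec k$. Since $k$-points are dense, the open set $U$ of Proposition~\ref{prop.open} has a $k$-point. That proposition shows that $X$ is $k$-unirational.
\end{proof}

\section{Appendix: Fourfolds}

In dimension four, known results on rational surfaces over non-closed fields leave only two kinds of possible exceptions.

\begin{prop}
Let $X$ be a smooth projective $\A^1$-connected fourfold over an algebraically closed field $k$. If $X$ is not unirational, then it is birational to a fibration over $\P^2_k$ whose generic fiber is a minimal surface of one of the following types:
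\begin{enumerate}[label=(\roman*)]
\item a del Pezzo surface of degree $1$ or $2$ and of Picard rank $1$;
\item a conic bundle with at least $8$ geometric singular fibers.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop.general}, $W$ and $B$ are surfaces and $W$ does not satisfy $(*)$. The surface $B$ is rationally connected, hence rational. The surface $W$ is geometrically unirational, hence geometrically rational. By the Lang--Nishimura lemma, $(*)$ is a birational invariant of smooth projective $K$-varieties, so we may assume that $W$ is minimal over $K$. By~\cite{Isk79}, $W$ is then either a del Pezzo surface of Picard rank $1$ or a conic bundle over a curve of genus zero.

Over a field of characteristic zero, a del Pezzo surface of degree at least $3$ with a rational point is unirational; see~\cite[Theorems 29.4 and 30.1]{Man86} and~\cite{Kol02}. So is a conic bundle over $\P^1$ with at most $7$ singular fibers and a rational point~\cite[Corollary 8]{KM17}. Thus $(*)$ holds unless $W$ is of type (i) or (ii).
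\end{proof}

\end{document}
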